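# Proofs of three conjectures on minimal bricks and minimal $k$-factor-critical graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lovász's conjecture that every minimal brick has two adjacent cubic vertices. We also prove that every minimal brick on $n$ vertices has at least $(2n+2)/5$ cubic vertices, which settles a conjecture of Norine and Thomas. Finally, we prove the conjecture of Favaron and Shi that every minimal $k$-factor-critical graph has minimum degree $k+1$. All three proofs rest on one inequality, which compares the obstructions to deleting two adjacent edges.

## 1. Introduction

Graphs are finite and simple. For $k\ge1$, a graph with at least $k+2$ vertices is *$k$-factor-critical* if deleting any $k$ vertices leaves a graph with a perfect matching. A *brick* is a 3-connected 2-factor-critical graph. A brick is *minimal* if deleting any edge leaves a graph that is not a brick. Minimal $k$-factor-critical graphs are defined in the same way. A vertex is *cubic* if it has degree 3.

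### The conjectures and previous results

**Lovász** conjectured that every minimal brick has two adjacent cubic vertices (see [4]). Chen, Feng and Lu [3] proved that there are two cubic vertices at distance at most 2, and proved the conjecture for average degree at least $4.5$. Chen and Ma [4] proved it for claw-free minimal bricks.

**Norine and Thomas** [16] conjectured that, for some $\alpha>0$, every minimal brick on $n$ vertices has at least $\alpha n$ cubic vertices. The general lower bounds were one [2], three [16] and then four [11]. Bruhn and Stein [1] found $n/9$ vertices of degree at most 4. The conjecture was known for average degree at least $4.6$ [6], for solid minimal bricks with $\alpha=2/5$ [9], and for claw-free minimal bricks with $\alpha=4/5$ [4].

**Favaron and Shi** [5] asked in 1998 whether every minimal $k$-factor-critical graph has minimum degree $k+1$. The affirmative answer is now known as their conjecture. It was proved for $k\in\{1,2,n-2,n-4,n-6,n-8,n-10\}$ [5, 7], for claw-free graphs [8], and for planar graphs [10].

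### New results

**Theorem 1.** *Every minimal brick has two adjacent cubic vertices.*

**Theorem 2.** *Let $G$ be a $(k+1)$-connected $k$-factor-critical graph on $n$ vertices, such that deleting any edge destroys at least one of these two properties. Then the vertices of degree at least $k+2$ induce a forest, and at least $(kn+2)/(2k+1)$ vertices have degree $k+1$. In particular, every minimal brick has at least $(2n+2)/5$ cubic vertices.*

**Theorem 3.** *For every $k\ge1$, every minimal $k$-factor-critical graph has minimum degree $k+1$.*

Section 6 gives arbitrarily large minimal bricks with $n/2+1$ cubic vertices and only two edges joining cubic vertices. So the best constant $\alpha$ lies between $2/5$ and $1/2$. We do not determine it.

### The method and related work

Lemma 5 resembles an argument in the work of Lu and Xue on wheel-like bricks [13, Lemma 3.12]. They contract odd sets of a brick to obtain a bipartite graph, and observe that a set with too few neighbours there would lift to a barrier or a 2-cut of the brick. Lemma 5 gives a Hall-type condition for the bipartite graph between an obstruction to deleting an edge and the components that the obstruction leaves. The new steps are Lemmas 6 and 9, which compare two obstructions.

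Comparing component sizes around a cycle comes from Mader's theorem on minimally $k$-connected graphs [15]. We also reprove his lemma on atoms [14]. For braces, the bipartite counterparts of bricks, the analogues of Theorems 1 and 2 are due to Zhang and Wang [17] and to Lou [12], respectively. The only substantial theorem we use without proof is Tutte's 1-factor theorem.

## 2. Witnesses

Throughout, $G$ is $k$-factor-critical with vertex set $V$. We identify components with their vertex sets, and $o(H)$ is the number of odd components of $H$. The set $N(X)$ consists of the vertices outside $X$ with a neighbour in $X$. A *$k$-cut* is a set of $k$ vertices whose deletion disconnects $G$.

By Tutte's theorem, a spanning subgraph $H$ of $G$ is $k$-factor-critical if and only if

$$o(H-S)\le |S|-k\quad\text{whenever } |S|\ge k. \tag{1}$$

The two sides of (1) always have the same parity.

**Lemma 4.**

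(a) *$G$ is $k$-connected.*

(b) *Let $X$ be the union of $t\ge1$ odd components of $G-S$, for some $S$. If $X\cup N(X)\ne V$, then $|N(X)|\ge t+k$. In particular, every vertex has degree at least $k+1$.*

*Proof.* A separating set with fewer than $k$ vertices can be enlarged to a separating set $S$ with exactly $k-1$ vertices. Then $G-S$ has an odd component. Deleting a vertex of another component leaves no perfect matching, a contradiction. This proves (a). For (b), part (a) gives $|N(X)|\ge k$, so (1) applies to $N(X)$. ∎

A *witness* for an edge $xy$ is a set $B\subseteq V$ satisfying at least one of the following:

- $|B|=k$, and $x,y$ lie in different components of $G-xy-B$;
- $|B|\ge k$ and $o(G-xy-B)>|B|-k$.

If $G-xy$ is not $k$-factor-critical, then $xy$ has a witness of the second kind. If $G$ is $(k+1)$-connected and $G-xy$ is not, then $xy$ has one of the first kind. Thus every edge of the graphs in Theorems 1–3 has a witness. A witness is *minimal* if no proper subset is a witness for the same edge.

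For a witness of the second kind, (1) and parity show that $G-xy-B$ has exactly $|B|-k+2$ odd components, and that $xy$ joins two of them. So for every witness, $x$ and $y$ lie in distinct components $K_x$ and $K_y$ of $G-xy-B$.

If $|B|>k$, then $K_x$ and $K_y$ are odd, and we call the other $|B|-k$ odd components *satellites*. They are also components of $G-B$. If $|B|=k$, no component is called a satellite. Counting odd components gives the following fact.

**(W)** *If $|B|>k$ and $T$ is a $k$-subset of $B$, then every perfect matching of $G-T$ contains $xy$.*

Call $A\subseteq V$ *cohesive* if $G[A]$ is 2-edge-connected and every $k$-cut either contains $A$ or is disjoint from $A$. Given such a set $A$, call a vertex $v$ *remote* if some $k$-cut disjoint from $A\cup\{v\}$ separates $v$ from $A$. Vertices of $A\cup N(A)$ are not remote. Let $\mu(X)$ be the number of vertices of $X$ that are not remote.

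If $G$ is $(k+1)$-connected, then $A=V$ is cohesive and $\mu(X)=|X|$. The general case is needed only for Theorem 3.

**Lemma 5.** *Let $A$ be cohesive, and let $B$ be a minimal witness for an edge $xy$ of $G[A]$. Let $\mathcal P$ consist of $K_y$ and the satellites, so that $|\mathcal P|=|B|-k+1$.*

(a) *If $1\le t<|\mathcal P|$, then any $t$ members of $\mathcal P$ together have at least $t+k$ neighbours in $B$.*

(b) *Every vertex of $B$ has a neighbour in a member of $\mathcal P$.*

*Proof.* (a) Here $|B|>k$, so all members of $\mathcal P$ are odd. If (a) fails, choose $B'\subsetneq B$ of size $t+k-1$ containing all neighbours in $B$ of the $t$ members. These members are odd components of $G-xy-B'$, and $t>|B'|-k$. Thus $B'$ is a smaller witness, a contradiction.

(b) If $|B|>k$, apply Lemma 4(b) to the satellites. Suppose $|B|=k$ and some $b\in B$ has no neighbour in $K_y$. Then $(B\setminus\{b\})\cup\{x\}$ is a $k$-cut containing $x$ but not $y$, contrary to cohesiveness. ∎

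## 3. Witnesses for two adjacent edges

**Lemma 6.** *Let $A$ be cohesive. Let $x\in A$ have degree at least $k+2$, and let $y,y'\in A$ be distinct neighbours of $x$. Let $B$ and $C$ be minimal witnesses for $xy$ and $xy'$. Let $K_x$ and $L_x$ be the components of $G-xy-B$ and $G-xy'-C$ that contain $x$. Then*

$$\mu(K)+\mu(L)<\mu(K_x)+\mu(L_x)$$

*for every component $K\ne K_x$ of $G-xy-B$ and every component $L\ne L_x$ of $G-xy'-C$.*

*Proof.* Call the components of $G-xy-B$ *rows* and those of $G-xy'-C$ *columns*. A *line* is a row or a column. The lines other than $K_x$ and $L_x$ are *outer*. Let $K_y$ be the row containing $y$, and $L_{y'}$ the column containing $y'$. Since $x$ is adjacent to both $y$ and $y'$,

$$y\in L_x\cup C,\qquad y'\in K_x\cup B. \tag{2}$$

Put $z=|B\cap C|$. Give a row $K$ the *weight* $w(K)=|K\cap C|$, and a column $L$ the weight $w(L)=|L\cap B|$. Every edge other than $xy$ and $xy'$ that leaves $K\cap L$ ends in

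$$\partial(K,L)=(K\cap C)\cup(L\cap B)\cup(B\cap C),$$

a set of size $w(K)+w(L)+z$.

An outer row of weight 0 is connected and avoids $C\cup\{x\}$, so it lies inside a column. If this row is $K_y$, the column is $L_x$, by (2). The symmetric statements hold for columns.

**Step 1. We have $z\le k$. If $z=k$, then $|B|=k$ or $|C|=k$.**

Otherwise $|B|,|C|>k$ and $B\cap C$ contains a $k$-set $T$. By (W), a perfect matching of $G-T$ contains both $xy$ and $xy'$, which is impossible.

**Step 2. We have $w(K_x)+w(L_x)+z\ge k$.**

If $K_x\cap L_x=\{x\}$, then $\partial(K_x,L_x)$ contains all neighbours of $x$ except $y$ and $y'$. There are at least $k$ of these.

Otherwise $\partial(K_x,L_x)\cup\{x\}$ separates $(K_x\cap L_x)\setminus\{x\}$ from $y$. This separating set contains $x$ but not $y$, so it is not a $k$-cut. By Lemma 4(a), it has at least $k+1$ vertices.

**Step 3. For every outer row $K$ and outer column $L$,**

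$$w(K)+w(L)+z\le k. \tag{3}$$

Let $\mathcal P$ consist of $K_y$ and the satellite rows. Let $\mathcal Q$ consist of $L_{y'}$ and the satellite columns. Let $p$ be the number of members of $\mathcal P$ contained in $L_x$, and $q$ the number of members of $\mathcal Q$ contained in $K_x$.

The neighbours in $B$ of those $p$ rows lie in $L_x\cup C$, and symmetrically for the $q$ columns. Lemma 5(a) therefore gives

$$
\begin{aligned}
w(L_x)+z&\ge p+k &&\text{if } 0<p<|\mathcal P|,\\
w(K_x)+z&\ge q+k &&\text{if } 0<q<|\mathcal Q|.
\end{aligned}\tag{4}
$$

*Case 1: $p=|\mathcal P|$ or $q=|\mathcal Q|$.* By symmetry assume $p=|\mathcal P|$. Lemma 5(b) gives $B\subseteq L_x\cup C$. So every outer column has weight 0 and lies inside a row. In particular $L_{y'}\subseteq K_x$, and $q>0$.

Suppose $q<|\mathcal Q|$. The other $|\mathcal Q|-q$ members of $\mathcal Q$ are satellites inside outer rows, so their neighbours lie in $C\setminus K_x$. By Lemma 4(b),

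$$|C|-w(K_x)\ge|\mathcal Q|-q+k.$$

Adding the second inequality of (4) gives $z\ge k+1$, contrary to Step 1.

Thus $q=|\mathcal Q|$, and by symmetry every outer row also has weight 0. Now (3) follows from $z\le k$.

*Case 2: $p<|\mathcal P|$ and $q<|\mathcal Q|$.* Here

$$w(K_x)+w(L_x)+z\ge p+q+k. \tag{5}$$

If $p=q=0$, this is Step 2. If exactly one of $p,q$ is positive, it follows from (4). If both are positive, add the inequalities in (4) and use $z\le k$.

*Mark* the members of $\mathcal P$ not contained in $L_x$ and the members of $\mathcal Q$ not contained in $K_x$. The *charge* of an outer line is its weight, minus 1 if it is marked.

The outer lines have total weight $|B|+|C|-2z-w(K_x)-w(L_x)$. Exactly $|B|+|C|-2k+2-p-q$ of them are marked. By (5), their total charge $D$ satisfies

$$D\le k-z-2. \tag{6}$$

Only a marked line of weight 0 has negative charge. Call such a line a *guest*. Each guest is a satellite and lies inside an outer line of the other kind, its *host*.

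If a host $Q$ has $t$ guests, then these guests together have at most $w(Q)+z$ neighbours. Lemma 4(b) gives $w(Q)+z\ge t+k$. In particular $w(Q)>0$, so no host is a guest. A host together with its guests has charge at least

$$w(Q)-1-t\ge k-z-1.$$

Suppose a host exists. If $z<k$, then every such group has nonnegative charge, so $D\ge k-z-1$. This contradicts (6).

If $z=k$, then by Step 1 and symmetry we may assume $|C|=k$. The set $C$ meets $A$, because $G[A]-xy'$ is connected, but it does not contain $x$. Hence $C$ is not a $k$-cut, and the only columns are $L_x$ and $L_{y'}$. Neither is a satellite, so $L_{y'}$ is the only host. Again $D\ge k-z-1$, a contradiction.

Therefore there are no guests, and all charges are nonnegative. By (6), any outer row $K$ and outer column $L$ satisfy

$$(w(K)-1)+(w(L)-1)\le k-z-2.$$

This is (3).

**Step 4. Conclusion.**

Let $K$ be an outer row and $L$ an outer column. By (2), the set $K\cap L$ contains none of $x,y,y'$. If it is nonempty, then $\partial(K,L)$ separates it from $x$. By (3) and Lemma 4(a), $\partial(K,L)$ is then a $k$-cut. This cut avoids $x$, so it is disjoint from $A$. Hence $\mu(K\cap L)=0$.

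This holds for every pair of an outer row and an outer column. Using (3) again, we obtain

$$\mu(K)+\mu(L)\le\mu(K\cap L_x)+\mu(L\cap K_x)+k-z.$$

The vertex $x$ has at least $k-z$ neighbours outside $\{y,y'\}\cup(B\cap C)$. These neighbours and $x$ itself lie in $(K_x\cup L_x)\setminus(K\cup L)$, and none is remote. Therefore

$$\mu(K_x)+\mu(L_x)\ge\mu(K\cap L_x)+\mu(L\cap K_x)+k-z+1.$$

The lemma follows. ∎

## 4. The conjectures of Norine–Thomas and Favaron–Shi

**Theorem 7.** *Let $Z$ be a cycle of a $k$-factor-critical graph such that $V(Z)$ is cohesive. If every edge of $Z$ has a witness, then some vertex of $Z$ has degree $k+1$.*

*Proof.* Write $Z=v_1v_2\cdots v_\ell v_1$, with indices modulo $\ell$, and take $A=V(Z)$. Fix a minimal witness $B_i$ for $v_iv_{i+1}$. Let $a_i$ and $b_i$ be the values of $\mu$ on the components of $G-v_iv_{i+1}-B_i$ containing $v_i$ and $v_{i+1}$, respectively.

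If every $v_i$ has degree at least $k+2$, then Lemma 6 at $v_i$ gives

$$b_i+a_{i-1}<a_i+b_{i-1}.$$

Summing over $i$ gives a contradiction. ∎

**Proof of Theorem 2.** Every edge has a witness, and there are no $k$-cuts. By Theorem 7, the vertices of degree at least $k+2$ induce a forest. Let $h$ be their number, and put $s=n-h$.

The bound is clear if $h=0$. Otherwise, counting the edges that leave the forest gives

$$(k+1)s\ge(k+2)h-2(h-1)=k(n-s)+2.$$

Hence $s\ge(kn+2)/(2k+1)$. ∎

**Proof of Theorem 3.** Suppose $G$ is minimal $k$-factor-critical and all its degrees are at least $k+2$. By Theorem 7, it suffices to find a cycle with cohesive vertex set. If $G$ has no $k$-cut, any cycle will do.

Otherwise choose a $k$-cut $S$ and a component $F$ of $G-S$ with $|F|$ as small as possible. We claim that every $k$-cut $T$ meeting $F$ contains $F$. This is Mader's lemma [14], and we include the proof.

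Suppose $T$ meets $F$ and some component $J$ of $G-T$ also meets $F$. Put $F'=V\setminus(F\cup S)$ and $J'=V\setminus(J\cup T)$. Define

$$
\begin{aligned}
W&=(F\cap T)\cup(S\cap T)\cup(S\cap J),\\
W'&=(F'\cap T)\cup(S\cap T)\cup(S\cap J').
\end{aligned}
$$

Then $|W|+|W'|=2k$. The set $W$ separates the nonempty set $F\cap J\subsetneq F$ from $F'$. By the choice of $F$, we have $|W|>k$, that is, $|F\cap T|>|S\cap J'|$.

It follows that $|W'|<k$, so $F'\cap J'=\emptyset$ by Lemma 4(a). Consequently

$$|J'|=|J'\cap F|+|J'\cap S|<|J'\cap F|+|T\cap F|\le|F|.$$

As $J'$ contains a component of $G-T$, this contradicts the choice of $F$. The claim is proved.

Every vertex of $F$ has at most $k$ neighbours outside $F$, hence at least two inside. So $G[F]$ contains a cycle. By the claim, its vertex set is cohesive. ∎

## 5. Lovász's conjecture

In this section $G$ is a brick and $k=2$. We use Lemma 6 with $A=V$, so that $\mu(X)=|X|$. A vertex is *large* if its degree is at least 4. A *fork* is a large vertex with at least two large neighbours.

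We need a standard variant of Tutte's theorem.

**Lemma 8.** *Let $H$ be a graph and $R\subseteq V(H)$. Suppose that, for every $W\subseteq V(H)$, at most $|W|$ odd components of $H-W$ are contained in $R$. Then $H$ has a matching covering $R$.*

*Proof.* Add a vertex if necessary to make the order even, and make all vertices outside $R$ pairwise adjacent. A perfect matching of the new graph yields the required matching.

If there is none, then by Tutte's theorem and parity, deleting some set $W$ leaves at least $|W|+2$ odd components. All but at most one of them lie in $R$. So $W\cap V(H)$ violates the hypothesis. ∎

In the next two lemmas, $xy$ is an edge with both ends large and $B$ is a witness for it. Put

$$R=V\setminus(B\cup K_y),\qquad S=B\cup\{y\}.$$

Then $N(R)\subseteq S$, and $x$ is the only neighbour of $y$ in $R$. If $|B|=2$, then $R=K_x$, because $G-B$ is connected.

**Lemma 9.** *Let $u\in R$, and let $uv$ be an edge that has a witness. Then there are a minimal witness $C$ for $uv$ and a component $L$ of $G-uv-C$ such that $|L\setminus\{u\}|\ge|K_y|$.*

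*Proof.* If some witness for $uv$ avoids $K_y$, take a minimal witness inside it, and let $L$ be the component containing $K_y$. We may therefore assume that **every witness for $uv$ meets $K_y$**. In particular $uv\ne xy$, so $v\in R\cup B$. Put $G'=G-uv$.

**Step 1. The following hold in $G'$.**

(a) *Every nonempty $X\subseteq R$ has at least three neighbours.*

(b) *Any $t\ge1$ disjoint, pairwise nonadjacent odd subsets of $R$ together have at least $t+2$ neighbours.*

Let $X$ be a smallest counterexample to (a), and let $W=N_{G'}(X)$. Since $|S|\ge3$, some vertex of $S$ lies outside $X\cup W$. So $W$ disconnects $G'$. As $G$ is 3-connected, $W$ is a witness for $uv$.

Therefore $W$ meets $K_y$, which forces $y\in W$ and $x\in X$. Since $x$ is large, $X\ne\{x\}$. All neighbours of $X\setminus\{x\}$ lie in $(W\setminus\{y\})\cup\{x\}$. So $X\setminus\{x\}$ is a smaller counterexample, a contradiction.

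For (b), take a counterexample with $t$ minimum, and let $W$ be the neighbourhood of its union. By (a), we have $3\le|W|\le t+1$. Since $o(G'-W)\ge t>|W|-2$, the set $W$ is a witness for $uv$. Again $y\in W$, and one of the $t$ sets contains $x$. Discarding that set leaves $t-1\ge1$ sets with at most $t$ neighbours, a contradiction.

Now fix a minimal witness $C$ for $uv$, and put $z=|B\cap C|$.

**Step 2. We have $z\le1$.**

Suppose $T\subseteq B\cap C$ and $|T|=2$. Since $C$ also meets $K_y$, we have $|C|>2$. By (W), the graph $G'-T$ has no perfect matching. By Step 1(b) and Lemma 8, it does have a matching $M'$ covering $R$.

Consider any matching of $G-T$ covering $R$, and keep only its edges that meet $R$. We claim that the set of vertices they cover does not depend on the matching.

- If $K_x$ is odd, then $R$ contains $|B|-1=|S\setminus T|$ odd components of $G-S$. So the covered set is $R\cup(S\setminus T)$.
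- If $K_x$ is even, then $R=K_x$ and $S\setminus T=\{y\}$. By parity, the covered set is $R$.

Take a perfect matching of $G-T$, and replace its edges meeting $R$ by the edges of $M'$ meeting $R$. This gives a perfect matching of $G'-T$, a contradiction.

**Step 3. A count of charges.**

In this proof, *rows* are the components of $G'[R]$ and *columns* are the components of $G'-C$. Their weights are $w(K)=|K\cap C|$ and $w(L)=|L\cap S|$. Put $\eta=1$ if $y\in C$, and $\eta=0$ otherwise.

Let $t_0$ be the number of satellite columns contained in $K_y\setminus\{y\}$, and put

$$\lambda=|C\cap K_y|-t_0.$$

If $t_0=0$, then $\lambda\ge1$. If $t_0>0$, then Lemma 4(b), applied to these satellites, gives

$$\lambda\ge2-z. \tag{7}$$

Thus $\lambda\ge1$ in both cases.

Mark $|B|-1$ rows, choosing them odd if $|B|>2$. This is possible because each odd component of $G[R]$ contains an odd row. Also mark the columns containing $u$ and $v$, and all satellite columns not contained in $K_y\setminus\{y\}$. This marks $|C|-t_0$ columns.

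As before, the charge of a line is its weight, minus 1 if it is marked. The rows have total weight $|C|-z-|C\cap K_y|$, and the columns have total weight $|B|+1-z-\eta$. So the total charge is

$$D=2-2z-\eta-\lambda. \tag{8}$$

Call a marked line of weight 0 a *guest*. A guest row lies inside a column. A guest column avoids $S$ and is not contained in $K_y\setminus\{y\}$, so it lies inside a row. In each case call the containing line its *host*.

All guests lie in $R$. If a host has two or more guests, they are all odd. Indeed, if $|B|=2$ there is only one marked row. If $|C|=2$, there are exactly two columns, and they cannot both avoid $S$.

By Step 1, the $t$ guests of a host $Q$ therefore have at least $t+2$ neighbours in $G'$. Each of these neighbours is counted by $w(Q)$ or belongs to $S\cap C$. Moreover, $y$ can be such a neighbour only if one of these guests contains $x$. Put $\eta_Q=\eta$ if a guest of $Q$ contains $x$, and $\eta_Q=0$ otherwise. Then

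$$w(Q)+z+\eta_Q\ge t+2.$$

In particular $w(Q)>0$, so no host is a guest. It follows that the guests are pairwise disjoint, and $\eta_Q\ne0$ for at most one host.

A host together with its guests has charge at least $1-z-\eta_Q$. Every remaining line has nonnegative charge, and has positive charge if its weight is at least 2.

**Step 4. We have $z=0$ and $|C\cap K_y|=1$, and at most one line has weight at least 2.**

If $z=1$, then Step 3 gives $D\ge-\eta$, whereas (8) gives $D=-\eta-\lambda$. Hence $z=0$, and $D\ge0$.

Suppose $\eta=1$. Then (8) forces $\lambda=1$ and $D=0$. A line of weight at least 2 must then be the host of a guest containing $x$. There is at most one such line.

Suppose $\eta=0$. Each line of weight at least 2, together with its guests if it has any, contributes at least 1 to $D=2-\lambda\le1$. There is such a line: Step 1(a), applied to the intersection of the row and the column containing $u$, shows that their weights sum to at least 3. So there is exactly one, and $\lambda=1$.

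In both cases $\lambda=1$. By (7), $t_0=0$, so $|C\cap K_y|=1$.

**Step 5. Conclusion.**

Write $C\cap K_y=\{c\}$. Suppose a column $L$ meets $K_y\setminus\{y\}$. All neighbours in $G$ of this intersection lie in $(L\cap S)\cup\{c\}$, and this set separates the intersection from $x$. Thus $w(L)\ge2$.

If $K_y\setminus\{y,c\}$ is nonempty, then by Step 4 it lies in a single column $L$. This column also contains two vertices of $S$. Since $u\in R$, we get $|L\setminus\{u\}|\ge|K_y|$.

If $|K_y|=1$, take the column containing $v$.

The remaining case is $K_y=\{y,c\}$ with $c\ne y$. Then $y$ has a neighbour in $B$. Since $z=0$, that neighbour lies in the same column as $y$, and this column has the required size. ∎

**Lemma 10.** *If $G$ has no two adjacent cubic vertices, then $R$ contains a fork.*

*Proof.* Suppose not. Then every large vertex in $R$ has at least three cubic neighbours.

Let $\mathcal F$ consist of $K_x$ and the satellites of $B$, so that $|\mathcal F|=|B|-1$. Let $B_3$ and $B_4$ be the sets of cubic and large vertices of $B$. For $K\in\mathcal F$, define:

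- $\delta(K)$, the number of large vertices of $K$ minus the number of cubic vertices of $K$;
- $a(K)$, the number of edges from $K$ to $B_3$;
- $b(K)$, the number of edges from cubic vertices of $K$ to $B_4$.

Counting the edges from large vertices of $K$ to cubic vertices gives

$$a(K)\ge3\delta(K)+b(K). \tag{9}$$

Since $G$ is 3-connected, $K_y$ has at least two neighbours in $B$. So at least $2-|B_4|$ edges join $K_y$ to $B_3$, and

$$\sum_{K\in\mathcal F}a(K)\le3|B_3|-\max\{0,\,2-|B_4|\}. \tag{10}$$

The cubic vertices form an independent set, so Lemma 4(b) gives the following.

**(H)** *If the members of $\mathcal A\subseteq\mathcal F$ contain at least one cubic vertex, then their cubic vertices have at least $2-\sum_{K\in\mathcal A}\delta(K)$ neighbours in $B_4$.*

Suppose $\delta(K)=0$ for some $K\in\mathcal F$. Then $K$ is even, so $|B|=2$. By (H), $B=B_4$ and $b(K)\ge2$. But then $a(K)=0$, contrary to (9).

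Let $r$ members of $\mathcal F$ have $\delta>0$, and let $r'$ have $\delta<0$. Then $r+r'=|B|-1$. By (9) and (10), $r\le|B_3|$. If $r'>0$, then (H) gives $|B_4|\ge r'+2$, and so $|B|\ge|B|+1$. Hence $\delta(K)\ge1$ for all $K\in\mathcal F$.

Now (9) and (10) give

$$3(|B|-1)\le3\sum_{K\in\mathcal F}\delta(K)\le3|B|-2|B_4|-2.$$

Thus $B_4=\emptyset$, and $\delta(K)=1$ for every $K$. By (H), no member of $\mathcal F$ contains a cubic vertex. So each member is a single large vertex.

In particular, $x$ has at least three neighbours in $B$. So there is a satellite. It has at least four neighbours in $B$, and hence $|B|\ge4$. On the other hand, (10) gives

$$3+4(|B|-2)\le3|B|-2,$$

that is, $|B|\le3$. This is a contradiction. ∎

**Proof of Theorem 1.** Suppose $G$ is a minimal brick with no two adjacent cubic vertices. A brick is not bipartite, so some edge has two large ends. Among all such edges $xy$, with their ends in either order, and all their witnesses $B$, make a choice that maximizes $|K_y|$.

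By Lemma 10, the set $R$ contains a fork $u$. Let $v_1,v_2$ be distinct large neighbours of $u$. For $i=1,2$, Lemma 9 gives a minimal witness $C_i$ for $uv_i$ and a component $L_i$ of $G-uv_i-C_i$ with

$$|L_i\setminus\{u\}|\ge|K_y|.$$

Let $U_i$ be the component of $G-uv_i-C_i$ containing $u$. By maximality, $|U_i|\le|K_y|$. Hence $L_i\ne U_i$. Lemma 6, applied at $u$, now gives

$$2|K_y|\le|L_1|+|L_2|<|U_1|+|U_2|\le2|K_y|,$$

a contradiction. ∎

## 6. An upper bound

**Proposition 11.** *For every $m\ge7$ there is a minimal brick with $2m-2$ vertices, exactly $m$ cubic vertices, and exactly two edges joining cubic vertices.*

*Proof.* Take vertices $v_1,\dots,v_m$ and $u_1,\dots,u_{m-2}$. Join $u_i$ to $v_i,v_{i+1},v_{i+2}$. Add the edges $v_iv_{i+3}$ for $1\le i\le m-3$, and the edges $v_1v_2$ and $v_{m-1}v_m$. Reversing both sequences is an automorphism.

The cubic vertices are $v_1$, $v_m$ and the $u_i$. The only edges between them are $v_1u_1$ and $v_mu_{m-2}$.

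*The graph is 3-connected.* Delete a set $T$ of at most two vertices. The edges $v_iv_{i+3}$ form three disjoint paths, and one of them avoids $T$. Let $J$ be the component containing that path. Every $u_i$ has a neighbour on the path, so it lies in $J\cup T$. Any vertex with three neighbours in $J\cup T$ also lies in $J\cup T$. This applies first to $v_3,\dots,v_{m-2}$, then to $v_2,v_{m-1}$, and finally to $v_1,v_m$.

*The graph is 2-factor-critical.* Up to reversal, the following table covers all pairs of deleted vertices.

| Deleted vertices | Edges chosen first |
|---|---|
| $v_i,v_j$ | none |
| $u_i,u_j$ | $v_1v_2$ and $v_{m-1}v_m$ |
| $u_i,v_j$ with $j\ge i+2$ | $v_1v_2$ |
| $u_i,v_{i+1}$ with $i\le m-3$ | $v_iv_{i+3}$ |

In each case, pair the remaining $u$'s with the remaining $v$'s in increasing order. Each $u_\ell$ is paired with $v_\ell$, $v_{\ell+1}$ or $v_{\ell+2}$, so we obtain a perfect matching.

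*The brick is minimal.* After deleting $v_iv_{i+3}$, the set $\{v_{i+1},v_{i+2}\}$ is a 2-cut. Every other edge has a cubic end. ∎
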